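\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Open Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Baire}{{\mathbb{N}^\mathbb{N}}}
\newcommand{\Cantor}{{\{0,1\}^\mathbb{N}}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mto}{\rightrightarrows}
\newcommand{\name}[1]{\textsc{#1}}
\newcommand{\cat}{{}^\frown}
\newcommand{\leqM}{\leq_{\mathrm{M}}}
\newcommand{\nleqM}{\nleq_{\mathrm{M}}}
\newcommand{\leqW}{\leq_{\mathrm{W}}}
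\newcommand{\nleqW}{\nleq_{\mathrm{W}}}
\newcommand{\equivW}{\equiv_{\mathrm{W}}}
\newcommand{\leqT}{\leq_{\mathrm{T}}}
\newcommand{\Med}{\mathfrak{M}}
\newcommand{\Wei}{\mathfrak{W}}
\newcommand{\Lat}{\mathfrak{L}}
\newcommand{\Tur}{\mathcal{D}}
\newcommand{\Ar}{\mathcal{N}_3}

\title{Rigidity and definability in the Weihrauch and Medvedev lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Weihrauch lattice carries many operations, from products and parallelization to iteration along a countable ordinal. Each is introduced by a construction on names, and it has been asked which of them can be defined from the others. We show that the order alone defines them all. More generally, the Weihrauch lattice has no non-trivial automorphism, and it is biinterpretable with third-order arithmetic without parameters. The same holds for the Medvedev lattice.

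The Turing degrees were recently shown to be rigid. Our contribution is the passage from there to uniform reducibility: a single formula determines the degree of an arbitrary problem from the position of the Turing degrees in the lattice.
\end{abstract}

\section{Introduction}

In 1967, \name{Rogers} \cite{rogers} asked which notions of computability theory can be recovered from a reducibility order alone. For the Turing degrees $\Tur$ the answer came in stages. \name{Shore} and \name{Slaman} defined the jump \cite{shoreslaman}. \name{Slaman} and \name{Woodin} showed that a complete description of the definable relations hinges on $\Tur$ being \emph{rigid}, that is, having no automorphism besides the identity \cite{slaman,slamanwoodin}. Rigidity was finally proved in \cite{openai}.

Here we settle the same problem for uniform reducibility, where it is particularly pressing. Work in the Weihrauch lattice $\Wei$ relies on a large supply of operations, all defined by manipulating names. A good example is the operator $^\dag$ of \name{Pauly} \cite{pauly-ordinals}, which iterates a problem along a countable ordinal. Its definition uses one particular representation of the countable ordinals, selected from several inequivalent ones, and nothing in it suggests that $^\dag$ is a feature of the order. Even for parallelization, \name{Pauly} \cite{pauly-update} asked whether it is definable from the order together with the other standard operations, and which further definability results hold.

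We prove the following, both for $\Wei$ and for the Medvedev lattice $\Med$.
\begin{itemize}
\item The lattice is rigid (Theorem \ref{theo:rigid}).
\item A relation on the lattice is first-order definable from the order, without parameters, iff the corresponding relation on problems is definable in third-order arithmetic (Theorem \ref{theo:biint}).
\end{itemize}
In particular parallelization, the parallel and compositional products, ordinal iteration and all the usual benchmark degrees are definable from $\leqW$ (Corollaries \ref{corr:operations} and \ref{corr:dagger}).

The closest earlier results are as follows. \name{Dyment} \cite{dyment} defined the Turing degrees inside $\Med$. \name{Lewis}, \name{Nies} and \name{Sorbi} \cite{lns} and \name{Shafer} \cite{shafer} showed that the theory of $\Med$ is equivalent to that of third-order arithmetic. \name{Lempp}, \name{Miller}, \name{Pauly}, \name{Soskova} and \name{Valenti} \cite{lmpsv} defined the degree of the identity in $\Wei$, and so obtained the same result for the theory of $\Wei$. These theorems code arithmetic into the lattice, but they do not connect a coded problem with its own degree. That connection is what we supply. On the side of operations, \name{Westrick} \cite{westrick} characterized $^\diamond$ in terms of the compositional product.

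The core of the paper consists of Theorem \ref{theo:medvedev} in Section \ref{sec:medvedev} and Theorem \ref{theo:weihrauch} in Section \ref{sec:weihrauch}. Neither uses the rigidity of $\Tur$. The main results are derived in Section \ref{sec:main}, and Section \ref{sec:iteration} applies them to ordinal iteration and the other operations. So that Theorem \ref{theo:rigid} does not rest on a preprint, Appendix \ref{sec:turing} contains a proof of the theorem from \cite{openai}.

\subsection{Mass problems}

A \emph{functional} is a partial computable map with one or more arguments from $\Baire$ and values in $\Baire$. If an argument is replaced by a finite string, the functional writes as much output as it can without reading past the end of that string. We write $\sqsubseteq$ for the prefix relation, $\cat$ for concatenation and $\langle\ ,\ \rangle$ for standard pairing functions.

A \emph{mass problem} is a set $A \subseteq \Baire$. We have $A \leqM B$ iff some functional maps every element of $B$ to an element of $A$. The degrees $[A]$ form the Medvedev lattice $\Med$. The join is given by $A \times B = \{\langle a,b\rangle \mid a \in A, b \in B\}$, and the meet by $0\cat A \cup 1\cat B$. See \cite{sorbi} for a survey. The degrees of singletons form a copy of $\Tur$.

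\begin{fact}[\name{Dyment} \cite{dyment}]
\label{fact:dyment}
The set $\{[\{x\}] \mid x \in \Baire\}$ is first-order definable in $(\Med,\leq)$ without parameters.
\end{fact}

\subsection{Weihrauch reducibility}

A \emph{problem} is a partial multivalued function $f : \subseteq \Baire \mto \Baire$. Thus each \emph{instance} $x \in \dom(f)$ has a non-empty set $f(x)$ of \emph{solutions}. Allowing other represented spaces would give no new degrees. We have $f \leqW g$ iff there are functionals $H$, $K$ such that for every $x \in \dom(f)$,
\[ H(x) \in \dom(g) \qquad \text{and} \qquad K(x,v) \in f(x) \text{ for all } v \in g(H(x)). \]
If this condition is violated at $x$, possibly by divergence, we say that $(H,K)$ \emph{fails at} $x$. The degrees $[f]$ form the lattice $\Wei$, with join $\sqcup$ and meet $\sqcap$. See \cite{survey} for a survey.

Let $\id_A$ be the identity on $A \subseteq \Baire$, and let $\id = \id_\Baire$. The following is well known, cf.~\cite{higuchipauly}.

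\begin{observation}
\label{obs:identities}
The map $[A] \mapsto [\id_A]$ is an order anti-isomorphism from $\Med$ onto the degrees below $[\id]$. Moreover, $f \sqcap \id \equivW \id_{\dom(f)}$ for every $f$.
\begin{proof}
We have $\id_B \leqW f$ iff $\dom(f) \leqM B$. The problems below $\id$ are the computable ones, and a computable $h$ is equivalent to $\id_{\dom(h)}$. Both claims follow.
\end{proof}
\end{observation}

\begin{fact}[\cite{lmpsv}]
\label{fact:lmpsv}
The degree $[\id]$ is first-order definable in $(\Wei,\leq)$ without parameters.
\end{fact}

\subsection{Definability over the Turing degrees}

Let $\Ar$ be the standard model of third-order arithmetic, with sorts $\N$, $\Baire$ and $\mathcal{P}(\Baire)$. Mass problems are objects of $\Ar$, and so are problems, via their graphs.

\begin{definition}
\label{def:located}
The many-sorted structure $\Med^+$ consists of $(\Med,\leq)$, of $\Ar$, and of the map $x \mapsto [\{x\}]$ from $\Baire$ to $\Med$. The structure $\Wei^+$ consists of $(\Wei,\leq)$, of $\Ar$, and of the map $x \mapsto [\id_{\{x\}}]$.

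A class $\mathcal{C}$ of mass problems is \emph{located} if the restriction of the degree map $A \mapsto [A]$ to $\mathcal{C}$ is first-order definable in $\Med^+$ without parameters. Located classes of problems are defined in the same way, using $\Wei^+$.
\end{definition}

In such definitions a statement like $A \leqM B$ or $f \leqW g$ may always be used, since it is a formula of $\Ar$. What we cannot do is compare a lattice variable with $[A]$ or $[f]$, until $A$ or $f$ is known to lie in a located class. In $\Med^+$ the singletons are located by definition. We shall enlarge the located class step by step until it contains everything.

\section{Locating mass problems}
\label{sec:medvedev}

The singletons above a mass problem only tell us which oracles compute one of its elements. They say nothing about uniformity. The main task is to find a rich enough family of mass problems whose uniform content can be expressed with singletons and lattice operations.

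\subsection{Discrete mass problems}

For a sequence $\vec{x} = (x_n)_{n \in \N}$ in $\Baire$, let $D(\vec{x}) = \{n \cat x_n \mid n \in \N\}$. This set is closed. The next lemma is a familiar diagonalization, of the kind used to show that non-trivial countable infima and suprema fail to exist in these lattices \cite{sorbi,higuchipauly}.

\begin{lemma}
\label{lem:discreteM}
For every $A$, the degree $[A]$ is the infimum of $\{[D(\vec{x})] \mid \vec{x} \in A^\N\}$.
\begin{proof}
Clearly $A \leqM D(\vec{x})$ for $\vec{x} \in A^\N$. Suppose $B \nleqM A$, and let $(\Phi_n)_{n \in \N}$ list the functionals. As $x \mapsto \Phi_n(n \cat x)$ does not map $A$ into $B$, there is $x_n \in A$ such that $\Phi_n(n \cat x_n)$ is undefined or outside $B$. Then $B \nleqM D(\vec{x})$.
\end{proof}
\end{lemma}

\subsection{Stripping words}

A \emph{word} is a finite sequence of natural numbers, called its letters. For a word $u$ and $K \subseteq \N$, let $u/K$ result from $u$ by deleting the longest suffix all of whose letters lie in $K$. For a sequence of words $w = (w_\ell)_{\ell \in \N}$ let $w/K = (w_\ell/K)_{\ell \in \N}$. Coding words by numbers, we treat such sequences as points of $\Baire$.

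\begin{observation}
\label{obs:strip}
Let $u$ be a word and $K, L \subseteq \N$.
\begin{enumerate}
\item If $K \subseteq L$, then $(u/K)/L = u/L$.
\item $u/(K \cap L)$ is the longer of the words $u/K$ and $u/L$.
\item $u/K$ depends only on which letters of $u$ belong to $K$.
\end{enumerate}
\end{observation}

For a finite or infinite binary sequence $S$ and $i \in \{0,1\}$, let $S^i$ be the set of positions where $S$ takes the value $i$.

\begin{definition}
For a sequence of words $w$ and $S \in \Cantor$, let
\[ R_w = \{ n \cat (w/\{n\}) \mid n \in \N \} \qquad \text{and} \qquad T_{w,S} = \{ 0 \cat (w/S^0),\ 1 \cat (w/S^1) \}. \]
\end{definition}

To solve $R_w$ one has to commit to one of infinitely many options, whereas $T_{w,S}$ is merely the meet of two singletons. The point of the following proposition is that the reductions in (2) may depend on $S$ in an arbitrary way.

\begin{proposition}
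\label{prop:strip}
The following are equivalent for a mass problem $E$ and a sequence of words $w$:
\begin{enumerate}
\item $R_w \leqM E$.
\item $T_{w,S} \leqM E \times \{S\}$ for every $S \in \Cantor$.
\end{enumerate}
\begin{proof}
Given $n \cat (w/\{n\})$ and $S$, put $i = S(n)$ and compute $w/S^i$ by Observation \ref{obs:strip}(1). This shows $(1) \Rightarrow (2)$.

Assume (2). Then $\Cantor$ is the union of the countably many sets
\[ \mathcal{S}_\Phi = \{ S \mid \Phi(z,S) \in T_{w,S} \text{ for all } z \in E \}. \]
By the Baire category theorem there are a functional $\Phi$ and a binary string $\sigma$ such that every string extending $\sigma$ has an extension in $\mathcal{S}_\Phi$. Let $m = |\sigma|$. For $z \in E$ and any binary string $\rho \sqsupseteq \sigma$ we then have:
\begin{enumerate}
\item[(a)] On suitable extensions of $\rho$, the functional $\Phi(z,\cdot)$ writes arbitrarily long outputs.
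\item[(b)] If $\Phi(z,\rho)$ writes the first symbol $i$, and writes $u$ as the word with index $\ell$, then $u = w_\ell/\rho^i$.
\end{enumerate}
Claim (a) is immediate. For (b), pad $\rho$ with the symbol $1-i$ until its length exceeds all letters of $w_\ell$, and extend the result to some $S \in \mathcal{S}_\Phi$. Then $u = w_\ell/S^i = w_\ell/\rho^i$ by Observation \ref{obs:strip}(3).

We describe an algorithm that finds an element of $R_w$ from $z \in E$. Call $K \subseteq \N$ \emph{available} once the algorithm has found a program computing $w/K$ from $z$. By Observation \ref{obs:strip}(2), the intersection of two available sets is available.

\medskip\noindent\emph{Claim.} Given $\tau \sqsupseteq \sigma$, we can find $\upsilon \sqsupseteq \tau$ and $i \in \{0,1\}$ such that the finite set $\upsilon^i$ is available.

\medskip
By (a), search for $\upsilon \sqsupseteq \tau$ such that $\Phi(z,\upsilon)$ writes a first symbol $i$. To compute $w_\ell/\upsilon^i$, search for $\rho_1 \sqsupseteq \upsilon$ on which the word with index $\ell$ is written. Then pad $\upsilon$ with the symbol $1-i$ up to length $|\rho_1|$, and search for an extension $\rho_2$ of the padded string on which that word is written. By (b) we have obtained $w_\ell/\rho_1^i$ and $w_\ell/\rho_2^i$. As $\rho_1^i \cap \rho_2^i = \upsilon^i$, the longer of the two is $w_\ell/\upsilon^i$. This proves the claim.

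\medskip
The algorithm starts by running, for each $n < m$, the reduction from (2) for the characteristic sequence of $\{n\}$. These are finitely many fixed functionals. If one of them returns the first symbol $1$, it goes on to produce $w/\{n\}$, and we are done. Otherwise $\N \setminus \{n\}$ is available for every $n < m$. We apply the claim to $\sigma$ and intersect, which yields an available finite set $K$ all of whose elements are at least $m$.

As long as $|K| \geq 2$, choose $\tau \sqsupseteq \sigma$ with $|\tau| > \max K$ that takes both values on $K$. This is possible as $\min K \geq m$. The claim provides $\upsilon$ and $i$, and we replace $K$ by its available proper subset $K \cap \upsilon^i$. After finitely many rounds we have $K \subseteq \{n\}$ for a known $n$. We output $n \cat (w/\{n\})$, using Observation \ref{obs:strip}(1).
\end{proof}
\end{proposition}

\begin{corollary}
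\label{corr:Rlocated}
The class of all $R_w$ is located.
\begin{proof}
By Proposition \ref{prop:strip}, $[R_w]$ is the least $\mathbf{e} \in \Med$ such that $[\{w/S^0\}] \wedge [\{w/S^1\}] \leq \mathbf{e} \vee [\{S\}]$ for all $S \in \Cantor$.
\end{proof}
\end{corollary}

\subsection{From stripped words to arbitrary mass problems}

Next we hide an arbitrary sequence $\vec{x}$ in a sequence of words $w$. The point $w/\{n\}$ will reveal $x_n$, and will otherwise be of no use for solving a given closed problem.

\begin{lemma}
\label{lem:hide}
Let $B \subseteq \Baire$ be closed and $B \nleqM D(\vec{x})$. Then there is $w$ with $D(\vec{x}) \leqM R_w$ and $B \nleqM R_w$.
\begin{proof}
Let $b_n \in \Cantor$ be the characteristic sequence of the graph of $x_n$. Call a word \emph{admissible at} $\ell = \langle n,j\rangle$ if the number of its letters different from $n$, counted with multiplicity, is congruent to $b_n(j)$ modulo $2$. Let $\mathcal{W}$ be the set of all $w$ such that each $w_\ell$ is admissible at $\ell$. As a product of non-empty countable discrete spaces, $\mathcal{W}$ is a non-empty Polish space. Deleting occurrences of $n$ does not affect the number of other letters, so $D(\vec{x}) \leqM R_w$ for all $w \in \mathcal{W}$.

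Suppose that $B \leqM R_w$ for all $w \in \mathcal{W}$. By the Baire category theorem there are a functional $\Phi$ and a finite sequence $p = (p_0,\ldots,p_{k-1})$ of admissible words such that the $w$ for which $\Phi$ maps $R_w$ into $B$ are dense in $\mathcal{W}_p = \{w \in \mathcal{W} \mid p \sqsubseteq w\}$.

Let $P_n$ be the set of finite prefixes of the points $w/\{n\}$ with $w \in \mathcal{W}_p$. A finite sequence $(u_\ell)_{\ell < r}$ of words belongs to $P_n$ iff for each $\ell < r$:
\begin{itemize}
\item if $\ell < k$, then $u_\ell = p_\ell/\{n\}$;
\item if $\ell \geq k$, then $u_\ell$ does not end in $n$, and it is admissible at $\ell$ in case $\ell$ has the form $\langle n,j\rangle$.
\end{itemize}
Indeed, no parity constraint arises at $\ell = \langle n',j\rangle \geq k$ with $n' \neq n$, because one of $u_\ell$ and $u_\ell \cat n$ is admissible there. Hence $P_n$ is decidable uniformly from $n \cat x_n$.

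Let $\tau \in P_n$. The set of $w \in \mathcal{W}_p$ with $\tau \sqsubseteq w/\{n\}$ is open and non-empty, so it contains some $w$ for which $\Phi$ maps $R_w$ into $B$. Therefore whatever $\Phi(n \cat \tau)$ writes is a prefix of an element of $B$, and $\tau$ has extensions in $P_n$ on which $\Phi$ writes arbitrarily long outputs. Given $n \cat x_n$, we can thus search for $\tau_0 \sqsubseteq \tau_1 \sqsubseteq \ldots$ in $P_n$ such that $\Phi(n \cat \tau_s)$ writes at least $s$ symbols. The limit of these outputs lies in $B$, as $B$ is closed. So $B \leqM D(\vec{x})$, a contradiction.
\end{proof}
\end{lemma}

\begin{theorem}
\label{theo:medvedev}
The class of all mass problems is located.
\begin{proof}
Let $B$ be closed. We claim that $[B]$ is the least $\mathbf{e} \in \Med$ satisfying
\[ \forall w \ \left( \mathbf{e} \leq [R_w] \ \Rightarrow \ B \leqM R_w \right). \]
Certainly $[B]$ satisfies this. If $B \nleqM E$, then Lemma \ref{lem:discreteM} gives $\vec{x}$ with $E \leqM D(\vec{x})$ and $B \nleqM D(\vec{x})$. Lemma \ref{lem:hide} then gives $w$ with $E \leqM R_w$ and $B \nleqM R_w$, so $[E]$ does not satisfy it. By Corollary \ref{corr:Rlocated} the displayed condition is expressible in $\Med^+$. Hence the closed mass problems are located.

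This includes all $D(\vec{x})$, and so Lemma \ref{lem:discreteM} defines $[A]$ from $A$ for arbitrary $A$.
\end{proof}
\end{theorem}

\section{Locating Weihrauch problems}
\label{sec:weihrauch}

By Observation \ref{obs:identities} and Fact \ref{fact:lmpsv}, the structure $\Wei^+$ contains a definable copy of $\Med^+$. So Theorem \ref{theo:medvedev} shows that the problems $\id_A$ are located. These are all computable, and it remains to gain control over solutions.

\subsection{Advice and constant problems}

\begin{definition}
Let $f$ be a problem, and let $A,B,C \subseteq \Baire$ with $C \neq \emptyset$.
\begin{enumerate}
\item $f_A$ has domain $\dom(f) \times A$, and $f_A(\langle x,a\rangle) = f(x)$.
\item $f^C$ has domain $\dom(f)$, and $f^C(x) = f(x) \times C$.
\item $c_{B,C}$ has domain $B$, and $c_{B,C}(x) = C$. We abbreviate $c_{\Baire,C}$ to $c_C$, and $c_{\{y\}}$ to $c_y$.
\end{enumerate}
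\end{definition}

So $f_A$ receives an element of $A$ as advice, while $f^C$ has to deliver an element of $C$ in addition to a solution. Note that $f \leqW c_y$ iff some functional $\Lambda$ satisfies $\Lambda(x,y) \in f(x)$ for all $x \in \dom(f)$.

\begin{proposition}
\label{prop:constants}
The map $([f],A) \mapsto [f]_A := [f_A]$ is well-defined, and definable in $\Wei^+$. The class of all $c_{B,C}$ is located.
\begin{proof}
By the definitions, $h \leqW f_A$ iff both $h \leqW f$ and $A \leqM \dom(h)$. By Observation \ref{obs:identities}, $[f_A]$ is therefore the greatest $\mathbf{h} \leq [f]$ with $\mathbf{h} \sqcap [\id] \leq [\id_A]$.

Both $h \leqW c_C$ and $h_C \leqW \id$ say that some functional $K$ satisfies $K(x,v) \in h(x)$ for all $x \in \dom(h)$ and $v \in C$. Hence $[c_C]$ is the greatest $\mathbf{h}$ with $\mathbf{h}_C \leq [\id]$. Finally, $[c_{B,C}] = [c_C]_B$.
\end{proof}
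\end{proposition}

A degree is in general not determined by the constant problems below it.

\begin{example}
Let $f$ be the characteristic function of a non-computable subset of $\N$, with instances $n \cat 0^\N$. Let $N$ be the set of non-computable points. Suppose $c_{B,C} \leqW f$. Either $B \subseteq N$, and then $c_{B,C} \leqW f_N$, or $B$ has a computable element, and then so has $C$. In both cases $c_{B,C} \leqW \id \sqcup f_N$. Yet $\id \sqcup f_N$ is strictly below $f$.
\end{example}

The obstacle disappears if each instance computes, however non-uniformly, an oracle that solves the entire problem. For $y \in \Baire$ let
\[ G(y) = \{u \in \Baire \mid y \leqT u\}. \]
This set is non-empty and closed under prefixing finite strings. In particular it is dense.

\begin{proposition}
\label{prop:cone}
Let $h \leqW c_y$ and $\dom(h) \subseteq G(y)$. Then $[h]$ is the supremum of $\{[c_{B,C}] \mid c_{B,C} \leqW h\}$. Consequently the class of all such $h$, for varying $y$, is located.
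\begin{proof}
Let $h \nleqW g$. We construct numbers $0 = n_0 < n_1 < \ldots$ and instances $x_0,x_1,\ldots$ of $h$, and put
\[ B = \{ n_e \cat x_e \mid e \in \N\}, \qquad C = \{ n_e \cat \langle x_e, s\rangle \mid e \in \N,\ s \in h(x_e) \}. \]
Then $c_{B,C} \leqW h$, whatever the choices. Stage $e$ ensures that the $e$-th pair of functionals $(H,K)$ does not reduce $c_{B,C}$ to $g$.

At the start of stage $e$ we have $n_0,\ldots,n_e$ and $x_0,\ldots,x_{e-1}$. For $d < e$ fix a functional $\Gamma_d$ with $\Gamma_d(x_d) = y$. Let $\Lambda$ witness $h \leqW c_y$. Consider the following attempt to reduce $h$ to $g$. On instance $x$, query $g$ at $H(n_e \cat x)$. Given an answer $v$, run $K(n_e \cat x, v)$ and read its output as $n \cat \langle x',s\rangle$.
\begin{itemize}
\item If $n = n_e$, output $s$.
\item If $n = n_d$ with $d < e$, output $\Lambda(x,\Gamma_d(x'))$.
\item Otherwise, diverge.
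\end{itemize}
As $h \nleqW g$, this attempt fails at some instance, which we take as $x_e$.

If $H(n_e \cat x_e)$ is not an instance of $g$, then $(H,K)$ is already defeated, and we put $n_{e+1} = n_e + 1$. Otherwise fix an answer $v \in g(H(n_e \cat x_e))$ for which the attempt produces no element of $h(x_e)$. Choose $n_{e+1} > n_e$ larger than the first symbol written by $K(n_e \cat x_e,v)$, if there is one.

Suppose that $K(n_e \cat x_e,v)$ belongs to the final set $C$. By the choice of $n_{e+1}$ it equals $n_d \cat \langle x_d,s\rangle$ with $d \leq e$ and $s \in h(x_d)$. If $d = e$, the attempt outputs $s \in h(x_e)$. If $d < e$, it outputs $\Lambda(x_e,y) \in h(x_e)$. Both contradict the choice of $v$. Hence $c_{B,C} \nleqW g$, which proves the first claim. The second follows with Proposition \ref{prop:constants}.
\end{proof}
\end{proposition}

\subsection{Discrete problems}

Call a problem \emph{discrete} if its domain has the form $D(\vec{x})$, and \emph{closed-valued} if all its solution sets are closed. For a problem $f$ and $\vec{x} \in \dom(f)^\N$, let $f[\vec{x}]$ be the discrete problem with domain $D(\vec{x})$ and $f[\vec{x}](n \cat x_n) = f(x_n)$. There are two counterparts to Lemma \ref{lem:discreteM}, one for instances and one for solutions.

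\begin{lemma}
\label{lem:discreteW}
For every $f$, the degree $[f]$ is the supremum of the degrees of the $f[\vec{x}]$ with $\vec{x} \in \dom(f)^\N$.
\begin{proof}
Clearly $f[\vec{x}] \leqW f$. Let $f \nleqW g$, and let $(H,K)$ be the $n$-th pair of functionals. The pair $x \mapsto H(n \cat x)$, $(x,v) \mapsto K(n \cat x,v)$ does not reduce $f$ to $g$. Let $x_n$ be an instance at which it fails. Then $f[\vec{x}] \nleqW g$.
\end{proof}
\end{lemma}

\begin{lemma}
\label{lem:closedW}
If $h$ is discrete, then $[h]$ is the infimum of the degrees of the discrete closed-valued problems $g$ with $h \leqW g$.
\begin{proof}
Let $k \nleqW h$. We choose $v_{e,a} \in h(a)$ for all $e \in \N$ and $a \in \dom(h)$, and put $g(a) = \{e \cat v_{e,a} \mid e \in \N\}$. Then $g$ is discrete and closed-valued, and $h \leqW g$.

Let $(H,K)$ be the $e$-th pair of functionals. The pair consisting of $H$ and $(z,v) \mapsto K(z, e \cat v)$ does not reduce $k$ to $h$, so it fails at some $z$. If $H(z)$ is an instance of $h$, let $v_{e,H(z)}$ be an answer that witnesses the failure. Choose all remaining $v_{e,a}$ arbitrarily. In either case $(H,K)$ fails at $z$ as a reduction of $k$ to $g$. So $k \nleqW g$.
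\end{proof}
\end{lemma}

\subsection{Removing the advice}

Proposition \ref{prop:cone} locates $h_{G(y)}$ whenever $h \leqW c_y$. We remove the advice in two steps. First it is moved from the instances to the solutions, which works for discrete problems. Then it is discarded from the solutions, which works for closed-valued ones.

\begin{lemma}
\label{lem:move}
Let $h$ be discrete and $G = G(y)$. Then $k \leqW h^G$ iff $k_G \leqW h_G$, for every problem $k$.
\begin{proof}
We have $(h^G)_G \leqW h_G$, by copying the advice to the output. This gives the implication from left to right.

Conversely, let $k_G \leqW h_G$. As $h_G \leqW h$, some pair $(H,K)$ reduces $k_G$ to $h$. Let $\dom(h) = D(\vec{x})$. Given $z \in \dom(k)$, search for a string $\tau$ such that $H$, on $z$ with advice beginning with $\tau$, writes a first symbol $n$. Then $H(\langle z,u\rangle) = n \cat x_n$ for every $u \in G$ extending $\tau$. Since $G$ is dense, we can compute each symbol of $n \cat x_n$ by searching for a finite extension of $\tau$ on which $H$ writes it.

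Query $h^G$ at $n \cat x_n$. The answer is some $\langle v,u\rangle$ with $v \in h(n \cat x_n)$ and $u \in G$. Now $\tau \cat u \in G$ and $H(\langle z, \tau \cat u\rangle) = n \cat x_n$, so $K(\langle z,\tau \cat u\rangle, v) \in k(z)$.
\end{proof}
\end{lemma}

\begin{corollary}
\label{corr:noisy}
The class of all $f^{G(y)}$ with $f \leqW c_y$ is located.
\begin{proof}
Write $G = G(y)$. First let $h \leqW c_y$ be discrete. Then $h_G \leqW c_y$ and $\dom(h_G) \subseteq G$, so $[h_G]$ is definable from $h$ and $y$ by Proposition \ref{prop:cone}. By Lemma \ref{lem:move}, $[h^G]$ is the greatest $\mathbf{k}$ with $\mathbf{k}_G \leq [h_G]$. By Proposition \ref{prop:constants} this is a definition in $\Wei^+$.

Now let $f \leqW c_y$ be arbitrary. Each $f[\vec{x}]$ is discrete and below $c_y$, and $(f[\vec{x}])^G = (f^G)[\vec{x}]$. By Lemma \ref{lem:discreteW}, $[f^G]$ is the supremum of the degrees of these problems, which we have just located.
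\end{proof}
\end{corollary}

\begin{lemma}
\label{lem:discard}
If $g$ is closed-valued and $g \leqW f^{G(y)}$, then $g \leqW f$.
\begin{proof}
Let $(H,K)$ be the given reduction, $x \in \dom(g)$ and $v \in f(H(x))$. The functional $u \mapsto K(x,\langle v,u\rangle)$ maps the dense set $G(y)$ into $g(x)$. So on any finite string it writes a prefix of an element of $g(x)$, and any string has extensions on which it writes arbitrarily long outputs. Given $x$ and $v$, search for $\tau_0 \sqsubseteq \tau_1 \sqsubseteq \ldots$ such that at least $s$ symbols are written on $\tau_s$. The limit of the outputs lies in the closed set $g(x)$.
\end{proof}
\end{lemma}

\begin{theorem}
\label{theo:weihrauch}
The class of all problems is located.
\begin{proof}
Let $g$ be discrete and closed-valued. There is $y$ with $g \leqW c_y$: take a list of one solution for each instance. We claim that for any such $y$, the degree $[g]$ is the least $\mathbf{e} \leq [c_y]$ satisfying
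\[ \forall f \leqW c_y \ \left( \mathbf{e} \leq [f^{G(y)}] \ \Rightarrow \ g \leqW f \right). \]
By Lemma \ref{lem:discard}, $[g]$ satisfies this. If $\mathbf{e} = [f] \leq [c_y]$ satisfies it, then $g \leqW f$, because $f \leqW f^{G(y)}$. By Proposition \ref{prop:constants} and Corollary \ref{corr:noisy}, the characterization is expressible in $\Wei^+$. So the discrete closed-valued problems are located.

Lemma \ref{lem:closedW} now locates all discrete problems, and Lemma \ref{lem:discreteW} then locates all problems.
\end{proof}
\end{theorem}

\section{Rigidity and biinterpretability}
\label{sec:main}

Throughout this section, $\Lat$ is either $\Med$ or $\Wei$. By the \emph{singleton degrees} of $\Lat$ we mean the $[\{x\}]$ in the first case and the $[\id_{\{x\}}]$ in the second. By Facts \ref{fact:dyment} and \ref{fact:lmpsv} and Observation \ref{obs:identities}, they form a copy of $\Tur$ that is definable without parameters. In $\Wei$ its order is reversed.

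\begin{proposition}
\label{prop:base}
An automorphism of $(\Lat,\leq)$ that fixes all singleton degrees is the identity.
\begin{proof}
Together with the identity on $\Ar$, such an automorphism $\pi$ is an automorphism of $\Lat^+$. By Theorem \ref{theo:medvedev} or \ref{theo:weihrauch} it preserves the graph of the degree map. As it fixes every object $f$ of $\Ar$, we get $\pi([f]) = [f]$.
\end{proof}
\end{proposition}

We now need the following theorem. A proof is given in Appendix \ref{sec:turing}.

\begin{theorem}[\cite{openai}]
\label{theo:turing}
The partial order $\Tur$ of Turing degrees is rigid.
\end{theorem}

\begin{theorem}
\label{theo:rigid}
The Medvedev lattice and the Weihrauch lattice are rigid.
\begin{proof}
An automorphism permutes the singleton degrees, since they form a definable set. By Theorem \ref{theo:turing} it fixes each of them. Apply Proposition \ref{prop:base}.
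\end{proof}
\end{theorem}

For first-order definability we use one more known result.

\begin{fact}[\name{Slaman} \& \name{Woodin} \cite{slaman,slamanwoodin}]
\label{fact:sw}
If $\Tur$ is rigid, then it is biinterpretable with second-order arithmetic. That is, there is a parameter-free interpretation of the standard model of second-order arithmetic in $(\Tur,\leq)$ under which the map sending a real to its Turing degree is definable without parameters.
\end{fact}

\begin{theorem}
\label{theo:biint}
Let $\Lat$ be $\Med$ or $\Wei$.
\begin{enumerate}
\item There is a parameter-free interpretation of $\Ar$ in $(\Lat,\leq)$ under which the degree map is definable without parameters.
\item A relation $P \subseteq \Lat^n$ is first-order definable in $(\Lat,\leq)$ without parameters iff
\[ \{(f_1,\ldots,f_n) \mid ([f_1],\ldots,[f_n]) \in P\} \]
is definable in $\Ar$ without parameters. Here the $f_i$ range over mass problems or problems, respectively.
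\end{enumerate}
\begin{proof}
(1) Apply Fact \ref{fact:sw} to the singleton degrees. This interprets the first two sorts of $\Ar$, together with the map from $x \in \Baire$ to its singleton degree.

For the third sort we code sets by subsets of an antichain, as is usual (cf.~\cite{lns,shafer}). Fix an arithmetically definable map $\theta : \Baire \to \Cantor$ such that $\theta(x)$ and $\theta(x')$ are Turing incomparable whenever $x \neq x'$. Such a map is provided by the standard finite extension construction of a perfect tree with pairwise incomparable paths. Let $\mathbf{a} \in \Med$ code the set
\[ \{x \in \Baire \mid \mathbf{a} \leq [\{\theta(x)\}]\}. \]
Membership is definable, and hence so is equality of coded sets. Every $A \subseteq \Baire$ has a code, since $\theta[A] \leqM \{\theta(x)\}$ iff $x \in A$. In $\Wei$ we do the same inside the definable copy of $\Med$.

We have interpreted $\Lat^+$ in $\Lat$ without parameters, with the lattice sort interpreted by itself. So Theorems \ref{theo:medvedev} and \ref{theo:weihrauch} give (1).

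(2) Reducibility is definable in $\Ar$, so any formula about degrees translates into a formula of $\Ar$ about representatives. Conversely, suppose that $\varphi$ defines the displayed set in $\Ar$. Then $(\mathbf{f}_1,\ldots,\mathbf{f}_n) \in P$ iff there are $f_1,\ldots,f_n$ satisfying $\varphi$ with $[f_i] = \mathbf{f}_i$ for all $i$. By (1) this can be said in $(\Lat,\leq)$.
\end{proof}
\end{theorem}

\section{Ordinal iteration and other definable operations}
\label{sec:iteration}

We begin with the questions from \cite{pauly-update}. The operations and problems named below are described in \cite{survey,brattkapauly,westrick}.

\begin{corollary}
\label{corr:operations}
The following are first-order definable in $(\Wei,\leq)$ without parameters:
\begin{enumerate}
\item the parallel product $\times$, the compositional product $\star$ and the implication $\rightarrow$;
\item finite parallelization $^*$, parallelization $\widehat{\phantom{f}}$ and the diamond operator $^\diamond$;
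\item the degrees of $\mathrm{LPO}$, $\lim$, $\mathrm{C}_\N$, $\mathrm{WKL}$, $\mathrm{UC}_\Baire$ and $\mathrm{C}_\Baire$;
\item the set of degrees of single-valued problems, and the set of degrees of Borel measurable functions on $\Baire$.
\end{enumerate}
\begin{proof}
The usual definition of each item is a formula of third-order arithmetic. Close it under $\equivW$ and apply Theorem \ref{theo:biint}.
\end{proof}
\end{corollary}

Now we return to iteration over countable ordinals. The representation $\delta_{\mathrm{nK}}$ from \cite{pauly-ordinals} is generated by three rules. The sequence $0\cat p$ names $0$. If $p$ names $\alpha$, then $1 \cat p$ names $\alpha+1$. If each $p_i$ names $\alpha_i$, then $2 \cat \langle p_0,p_1,\ldots\rangle$ names $\sup_i \alpha_i$.

The problem $f^\dag$ is defined by recursion on such a name. At a successor step it applies $f$ to an instance computed from the results so far, and at a supremum it collects countably many runs. Restricting to names of ordinals below $\alpha$ gives $f^{\dag,\alpha}$. Both constructions are monotone with respect to $\leqW$ \cite[Section 6]{pauly-ordinals}, so they act on degrees.

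To speak about ordinals inside $\Wei$, let $\mathbf{o}_\alpha$ be the degree of the identity on $\theta[\delta_{\mathrm{nK}}^{-1}(\alpha)]$, with $\theta$ as in the proof of Theorem \ref{theo:biint}. It codes the set of names of $\alpha$, so $\alpha \mapsto \mathbf{o}_\alpha$ is injective.

\begin{corollary}
\label{corr:dagger}
The following are first-order definable in $(\Wei,\leq)$ without parameters:
\begin{enumerate}
\item the operator $\mathbf{f} \mapsto \mathbf{f}^\dag$;
\item the relation $\{(\mathbf{o}_\alpha,\mathbf{o}_\beta) \mid \alpha \leq \beta < \omega_1\}$;
\item the map $(\mathbf{f},\mathbf{o}_\alpha) \mapsto \mathbf{f}^{\dag,\alpha}$.
\end{enumerate}
\begin{proof}
The graphs of $\delta_{\mathrm{nK}}$ and of $f^\dag$ are given by inductive definitions over $\Baire$, with ordinals coded by well-orders on subsets of $\N$. Such definitions can be written out in $\Ar$. Apply Theorem \ref{theo:biint}.
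\end{proof}
\end{corollary}

So ordinal iteration is intrinsic to the Weihrauch lattice, even though it was introduced through a choice of representation. The same holds for each of its stages, uniformly in the ordinal.

Our proofs make essential use of problems without computable instances, and of the access that a reduction has to its original input. They leave the following open.

\begin{question}
Is the lattice of Weihrauch degrees above $[\id]$ rigid? Are the strong Weihrauch degrees, or the continuous Weihrauch degrees?
\end{question}

\appendix
\section{Rigidity of the Turing degrees}
\label{sec:turing}

We claim no novelty for this appendix. Theorem \ref{theo:turing} is from \cite{openai}. To the best of our knowledge, so is the idea of recovering a real number from a confined walk driven by four values of the automorphism. The version below starts from the theorem of \name{Nerode} and \name{Shore} \cite{nerodeshore} that every automorphism of $\Tur$ fixes all degrees above some degree $\mathbf{z}$. The degree of a real number is that of its binary expansion.

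\begin{proof}[Proof of Theorem \ref{theo:turing}]
Let $\pi$ be an automorphism of $\Tur$, and let $t > 0$ be a real of degree $\mathbf{t}$. We show $\pi^{-1}(\mathbf{t}) \leq \mathbf{t}$. Applying this to $\pi^{-1}$ as well gives $\pi(\mathbf{t}) = \mathbf{t}$.

Choose $F : \R \to \Cantor$ such that $F(x)$ has degree $\pi(\deg x)$. The map $F$ is countable-to-one. With $\mathbf{z}$ as above, $\pi(\mathbf{x}) \leq \pi(\mathbf{x} \vee \mathbf{z}) = \mathbf{x} \vee \mathbf{z}$ for all $\mathbf{x}$. Hence the graph of $F$ is covered by the graphs of countably many continuous functions with Borel domains.

\medskip\noindent\emph{Fixing the reductions.} Put $\lambda_1 = 1$ and $\lambda_2 = -t$. The reals $x$ and $x + \lambda_i y$ compute each other relative to $y$ and $t$. As $\pi$ preserves joins, $F(x)$ and $F(x+\lambda_i y)$ compute each other relative to $F(y)$ and $F(t)$.

So there are a non-meagre set $P \subseteq \R^2$, functions $\Psi,\Theta,\Psi_1,\Psi_2$ from our countable family and functionals $\Gamma_i,\Delta_i$ with the following property. For $(x,y) \in P$ we have $\Psi(x) = F(x)$ and $\Theta(y) = F(y)$, and for $i = 1,2$
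\begin{equation}
\label{eq:walk}
\Gamma_i\big(\Psi(x),\Theta(y),F(t)\big) = \Psi_i(x+\lambda_i y), \qquad \Delta_i\big(\Psi_i(x+\lambda_i y),\Theta(y),F(t)\big) = \Psi(x).
\end{equation}
Let $Q \supseteq P$ be the Borel set of all $(x,y)$ for which all terms in \eqref{eq:walk} are defined and the equations hold. Choose bounded open intervals $U,V$ such that $P$ is non-meagre in every non-empty open subset of $U \times V$. By the Baire property, $Q$ is comeagre in $U \times V$.

The function $\Psi$ agrees with $F$ at uncountably many points of $U$, so it is not constant there. By continuity there are a position $j$, a bit $b$ and disjoint open intervals $I < J$ in $U$ such that, on the domain of $\Psi$, we have $\Psi(u)(j) = b$ for $u \in I$ and $\Psi(u)(j) \neq b$ for $u \in J$. Let $L$ be the least interval containing $I \cup J$.

\medskip\noindent\emph{Choosing parameters.} Comeagre many $(x,y,y') \in L \times V \times V$ satisfy the following, where $a = y - y'$.
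\begin{enumerate}
\item[(i)] If $m,n \in \N$ and $u = x + (m - nt)a$ lies in $U$, then $(u,y) \in Q$ and $(u,y') \in Q$.
\item[(ii)] If $\pi^{-1}(\mathbf{t}) \leq \mathbf{t} \vee \deg x \vee \deg y \vee \deg y'$, then $\pi^{-1}(\mathbf{t}) \leq \mathbf{t}$.
\end{enumerate}
For (i), note that $(x,y,y') \mapsto (u,y)$ and $(x,y,y') \mapsto (u,y')$ are linear surjections, so preimages of meagre sets are meagre. Item (ii) is the usual cone avoidance for generic points.

By the Kuratowski-Ulam theorem we can fix $(x,y) \in P \cap (L \times V)$ such that (i) and (ii) hold for comeagre many $y' \in V$. The second projection of $P$ is non-meagre in every subinterval of $V$. So we can choose such a $y'$ in that projection, with $a > 0$ and with both $a$ and $ta$ smaller than the lengths of $I$ and $J$. Now $\Psi(x) = F(x)$, $\Theta(y) = F(y)$ and $\Theta(y') = F(y')$.

\medskip\noindent\emph{The walk.} Let $u_0 = x$. Let $u_{k+1} = u_k + a$ if $\Psi(u_k)(j) = b$, and $u_{k+1} = u_k - ta$ otherwise. The walk never steps up from $J$ and never steps down from $I$. By induction it stays in $L$, and by (i) each $\Psi(u_k)$ is defined.

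If $u_{k+1} = u_k + \lambda_i a$, then $u_k + \lambda_i y = u_{k+1} + \lambda_i y'$. By (i) and \eqref{eq:walk},
\[ \Psi(u_{k+1}) = \Delta_i\Big( \Gamma_i\big(\Psi(u_k),F(y),F(t)\big), F(y'), F(t) \Big). \]
Hence $F(x)$, $F(y)$, $F(y')$ and $F(t)$ together compute the number $n_k$ of downward steps among the first $k$ steps, as a function of $k$. Since $u_k - x = (k - (1+t)n_k)a$ is bounded, $n_k/k$ converges to $1/(1+t)$ with error $O(1/k)$. So these four values compute $t$, which means
\[ \mathbf{t} \leq \pi(\mathbf{t} \vee \deg x \vee \deg y \vee \deg y'). \]
By (ii), $\pi^{-1}(\mathbf{t}) \leq \mathbf{t}$.
\end{proof}

\end{document}
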